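\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bd}{{\mathbf d}}
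\newcommand{\one}{{\mathbf 1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Correlations along diagonal curves]{Correlations of multiplicative functions along circles and diagonal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the two-point conjectures of Chowla and Elliott on circles, and more generally on the curves $y^b=A+Bx^a$ with $A,B,a,b\neq0$ and $1/a\notin\N$. Real multiplicative functions bounded by one, evaluated at the two coordinates, are asymptotically uncorrelated on the lattice points that lie within a fixed distance of a large dilate of an arc of the curve. This holds for every large dilate, with ordinary averages, and uniformly in the functions. When $b/a$ is a non-integer rational we also treat correlations of every order. The proof rests on an orthogonality criterion that compares K\'atai's sums with the corresponding integrals, and on a dimension-free estimate for sums of independent random matchings.
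\end{abstract}

\maketitle

\section{Introduction and main results}

The conjectures of Chowla and Elliott express the belief that integers tied by an additive relation factor independently of each other. For the Liouville function $\lambda$, the first non-trivial instance is that $\lambda(m)\lambda(m+1)$ has mean zero. Tao \cite{T16} proved this for logarithmic averages, and Tao and Ter\"av\"ainen \cite{TT19} did the same for correlations of odd order. After quantitative work of Helfgott and Radziwi{\l}{\l} \cite{HR21} and Pilatte \cite{P23}, the two-point case with ordinary averages was obtained in the recent preprint \cite{O26}.

Frantzikinakis \cite{F20} extended the logarithmic results to correlations along a deterministic and totally ergodic sequence. He also asked whether multiplicative functions remain uncorrelated when each is evaluated along a different sequence \cite[Problem~2]{F20}. For two Beatty sequences and logarithmic averages this was confirmed by Crn\v{c}evi\'c, Hern\'andez, Rizk, Sereesuchart, and R.~Tao \cite{CHRST} and by Ter\"av\"ainen and Walker \cite{TW23}.

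In geometric terms, all these theorems concern lattice points on or near a straight line, and their proofs use the fact that a dilation maps a line to a parallel line. Our first goal is to prove such a theorem for lattice points near a curve. For example, Theorem~\ref{T:main} below gives
\begin{equation}\label{E:circle}
\sum_{m<\sqrt N}\lambda(m)\,\lambda\big(\big[\sqrt{N-m^2}\,\big]\big)=o(\sqrt N)\qquad (N\to\infty),
\end{equation}
with no exceptional values of $N$. The closest earlier result on curves that we know of is due to Matom\"aki and Radziwi{\l}{\l} \cite[Theorem~2]{MR16}. It treats a strip around a hyperbola whose width tends to infinity. In such a strip each coordinate is averaged over a short interval. In \eqref{E:circle} the width is bounded and there is no such average, just as in the Chowla conjecture itself.

Our second goal is to treat correlations of arbitrary order. It follows from Theorem~\ref{T:higher}, for instance, that for every $\ell\in\N$ we have, as the integer $N$ tends to infinity,
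$$
\sum_{m\leq N}\lambda(m)\prod_{j=1}^{\ell}\lambda\big([m^2/N]+jN\big)=o(N).
$$

\subsection{Definitions and notation}
We write $\U$ for the closed complex unit disc, $\T:=\R/\Z$, $e(x):=e^{2\pi ix}$, and $[x]$ for the integer part of $x$. The symbol $\E$ denotes the average over a finite set and $\bE$ denotes the expectation of a random variable. Functions on $\N$ are extended by zero to $\Z$. Unless stated otherwise, $o(\cdot)$ refers to the limit $X\to\infty$ through the real numbers.

\begin{definition}
A multiplicative function $f\colon\N\to\U$ is \emph{strongly aperiodic} if for every Dirichlet character $\chi$ we have
$$
\min_{|t|\leq X}\sum_{p\leq X}\frac{1-\operatorname{Re}(f(p)\chi(p)p^{-it})}{p}\to\infty .
$$
We say that $f$ is \emph{admissible, with mean $\mu_f$}, in either of the following cases:
\begin{itemize}
\item[(R)] $f\colon\N\to[-1,1]$ is multiplicative, it may depend on $X$, and $\mu_f:=\E_{n\leq X}f(n)$;
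\item[(A)] $f\colon\N\to\U$ is strongly aperiodic, it does not depend on $X$, and $\mu_f:=0$.
\end{itemize}
\end{definition}
The Liouville and M\"obius functions are strongly aperiodic (see \cite{MRT15}).

\begin{definition}
Let $a,b$ be non-zero real numbers and let $I\subset(0,\infty)$ be compact. A function $\phi$ is \emph{diagonal on $I$ with exponents $(a,b)$} if
$$
\phi(s)=(A+Bs^a)^{1/b},
$$
where $A,B$ are non-zero real numbers and $A+Bs^a>0$ for $s\in I$.
\end{definition}

\subsection{Two-point correlations}
All intervals below have positive length.

\begin{theorem}\label{T:main}
Let $\phi$ be diagonal on a compact interval $I$ with exponents $(a,b)$, where $1/a\notin\N$. Let $J\subset\R$ be a bounded interval and
$$
\Lambda_X:=\{(m,n)\in\N^2\colon\ m/X\in I,\ \ X\phi(m/X)-n\in J\}.
$$
Then $|\Lambda_X|=(|I||J|+o(1))X$ and the following hold:
\begin{enumerate}[(i)]
\item Uniformly over all multiplicative functions $f,g\colon\N\to[-1,1]$,
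$$
\E_{(m,n)\in\Lambda_X}f(m)\,g(n)=\E_{m\leq X}f(m)\cdot\E_{n\leq X}\,g(n)+o(1).
$$
\item If $f\colon\N\to\U$ is strongly aperiodic, then uniformly over all multiplicative functions $g\colon\N\to\U$,
$$
\E_{(m,n)\in\Lambda_X}f(m)\,g(n)=o(1).
$$
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ For $J=[0,1)$ the second coordinate is $n=[X\phi(m/X)]$. The theorem applies to the Fermat curves $x^k+y^k=1$ for all real $k>1$, and to the ellipses and hyperbolas $y^2=A+Bx^2$.

$\bullet$ Part (i) needs no aperiodicity assumption and has no local factors. It is false for lines, that is, for $a=b=1$. To see this, take $\phi(s)=1+s$, $J=[0,1)$, an even integer $X$, and let $f=g$ be the indicator of the odd numbers.

$\bullet$ The uniformity is useful, since it allows conditions on the large prime factors of $m$ and $n$, which depend on $X$.
\end{remarks}

\subsection{Correlations of higher order}
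Under an arithmetic condition on the exponents we can handle any number of functions.

\begin{theorem}\label{T:higher}
Let $\ell\in\N$. For $j=1,\ldots,\ell$, let $h_j\in\Z$ and let $\phi_j$ be diagonal on a compact interval $I$ with exponents $(a,b_j)$, where $1/a\notin\N$ and $b_j/a\in\Q\setminus\Z$. If $f$ is admissible, then
$$
\sum_{m/X\in I}(f(m)-\mu_f)\prod_{j=1}^\ell g_j\big([X\phi_j(m/X)]+h_j\big)=o(X)
$$
uniformly over all multiplicative functions $g_1,\ldots,g_\ell\colon\N\to\U$.
\end{theorem}

\begin{remark}
The functions $\phi_j$ need not be distinct. So on large dilates of an arc of $y^2=x^3+1$, the sign $\lambda(m)$ is asymptotically independent of the whole pattern $(\lambda(n+1),\ldots,\lambda(n+\ell))$.
\end{remark}

\subsection{Sign patterns and large prime factors}
Let $P^+(n)$ be the largest prime factor of $n$ and let $\varrho$ be the Dickman function.

\begin{corollary}\label{C:signs}
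Let $k>1$. For $m<X$ put $n:=[(X^k-m^k)^{1/k}]$. As $X\to\infty$, the proportion of positive integers $m<X$ for which
\begin{enumerate}[(i)]
\item $(\lambda(m),\lambda(n))$ equals a given pair of signs tends to $1/4$;
\item $P^+(m)\leq X^{1/u}$ and $P^+(n)\leq X^{1/v}$ tends to $\varrho(u)\varrho(v)$, for all $u,v\geq1$;
\item $P^+(m)<P^+(n)$ tends to $1/2$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{C:smooth}
Let $k>1$ and $\ve>0$. For every sufficiently large $N$ there are $\gg_{k,\ve}N^{1/k}$ pairs $(m,n)\in\N^2$ such that
$$
N\leq m^k+n^k\leq N+\ve N^{1-1/k}\quad\text{and}\quad P^+(mn)\leq N^\ve .
$$
\end{corollary}

\subsection{Proof strategy}
We write the correlation as $\sum_mf(m)G(m)$, where $G$ is a function of a real variable. The criterion of Daboussi and K\'atai \cite{K86} (see also \cite{BSZ13}) requires the sums $\sum_mG(pm)\overline{G(qm)}$ to be small. These are again correlations along diagonal curves, so nothing is gained. We show in Proposition~\ref{P:criterion} that it is enough for such sums to be close to the corresponding \emph{integrals}, however large these are. The only deep input from number theory, the short interval estimates of \cite{MR16,MRT15}, enters here.

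By Poisson summation, we are left with correlations twisted by a non-linear phase (Proposition~\ref{P:twisted}). On a diagonal curve, dilations of either coordinate act as affine maps of $t=x^a$. We can therefore average over a finite set of affine substitutions that is well adapted to all the relevant dilations. We dilate by integers $d$ of one size that have many prime factors, so that the products $dn$ are confined to a sparse set. That the multiples of the integers in $[D,2D]$ are sparse is a classical fact of Erd\H{o}s \cite{E35}. The use of dilations with unusually many prime factors to avoid logarithmic averaging is taken from the recent work of OpenAI; see \cite{O26} and the account in \cite[Section~1.2]{W26}. We do not use any theorem from these papers.

After the averaging, the non-linear phase behaves like a family of independent random variables, and the multiplicative functions have too few degrees of freedom to follow it. For Theorem~\ref{T:higher} a union bound finishes the proof. On the circle the phases are independent only in large blocks and the union bound fails. We use instead Lemma~\ref{L:matchings}, which is proved by applying the matrix Hoeffding inequality in a symmetric tensor power. This is modelled on the lower bounds for locally decodable codes of Kerenidis and de Wolf \cite{KW04} and on the tensor power argument of Bri\"et and Gopi \cite{BG}.

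\subsection{Some open problems}
Our results do not settle \cite[Problem~2]{F20}, which concerns sequences whose graphs are asymptotically straight. We need curvature at the scale $X$ in order to produce independent phases. We also make essential use of the affine symmetries of diagonal curves, although we do not expect the conclusion to depend on them.

\begin{problem}
Does Theorem~\ref{T:main} hold for every smooth $\phi\colon I\to(0,\infty)$ whose first two derivatives do not vanish?
\end{problem}

The assumption $b_j/a\notin\Z$ in Theorem~\ref{T:higher} leaves out concentric circles.

\begin{problem}
Let $\ell\geq2$. Is it true that $\sum_{m<\sqrt N}\lambda(m)\prod_{j=1}^\ell\lambda([\sqrt{jN-m^2}\,])=o(\sqrt N)$?
\end{problem}

\section{Background in number theory and probability}

\subsection{Multiplicative functions in short intervals}
Mean values of real multiplicative functions vary slowly (see \cite[Lemma~4]{MR16} and its proof). For every $c>0$, uniformly over multiplicative $f\colon\N\to[-1,1]$, we have
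\begin{equation}\label{E:lip}
\E_{n\leq cX}f(n)=\E_{n\leq X}f(n)+o(1).
\end{equation}

Let $Q_1\geq P_1\geq(\log Q_1)^{480}$, with $P_1$ sufficiently large, and for $j\geq2$ let
$$
P_j:=\exp\big(j^{4j}(\log Q_1)^{j-1}\log P_1\big),\qquad Q_j:=\exp\big(j^{4j+2}(\log Q_1)^j\big).
$$
Let $\CS_Y$ be the set of positive integers that have a prime factor in $[P_j,Q_j]$ for every $j$ with $Q_j\leq\exp(\sqrt{\log Y})$. A standard upper bound sieve (see \cite[Section~2]{MR16}) gives for every $c>0$ that
\begin{equation}\label{E:sieve}
\limsup_{Y\to\infty}\E_{n\leq cY}\one_{n\notin\CS_Y}\ll\frac{\log P_1}{\log Q_1},
\end{equation}
with an absolute implied constant. The next result consists of \cite[Theorem~3]{MR16} and \cite[Theorem~A.2]{MRT15}, both with $\eta=1/12$.

\begin{theorem}\label{T:MR}
Fix $P_1,Q_1$ as above and $h\geq Q_1$. Suppose that either $f\colon\N\to[-1,1]$ is multiplicative, possibly depending on $Y$, and $\nu:=\E_{Y\leq n\leq2Y}(f\one_{\CS_Y})(n)$, or $f$ is strongly aperiodic and $\nu:=0$. Then, with an absolute implied constant,
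$$
\limsup_{Y\to\infty}\frac1Y\int_Y^{2Y}\Big|\frac1h\sum_{y\leq n\leq y+h}(f\one_{\CS_Y})(n)-\nu\Big|^2dy\ll\frac{(\log h)^{1/3}}{P_1^{1/12}}.
$$
\end{theorem}

\subsection{Radicals}\label{SS:radicals}
We use the theorem of Besicovitch \cite{B40}: if $q\in\N$ and $p_1,\ldots,p_r$ are distinct primes, then the numbers $p_1^{e_1/q}\cdots p_r^{e_r/q}$, with integers $0\leq e_i<q$, are linearly independent over $\Q$.

\subsection{Random matrices}
Let $A_1,\ldots,A_N$ be independent random Hermitian operators of norm at most $1$ on a Hilbert space of finite dimension $n$. Integrating the tail bound in the matrix Hoeffding inequality \cite[Theorem~1.3]{Tr12} gives
\begin{equation}\label{E:hoeffding}
\bE\Big\Vert\sum_{i=1}^N(A_i-\bE A_i)\Big\Vert\ll\sqrt{N\log(2n)}.
\end{equation}

\section{Proof of the main results}

In this section we reduce our results to two propositions, which are proved in Sections~\ref{S:criterion} and \ref{S:twisted}. To obtain uniformity, we allow the functions $g,g_j$ to depend on $X$ from now on.

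\begin{definition}
A function $G\in C^2(\R)$, depending on $X$, is \emph{regular} if for some $C\geq1$ independent of $X$ it is supported in $[X/C,CX]$ and $|G|,|G'|,|G''|\leq C$. It is \emph{well sampled} if
$$
\sum_{m\in\Z}G(m)=\int_\R G(x)\,dx+o(X).
$$
\end{definition}

\begin{proposition}\label{P:criterion}
Let $G$ be regular. Suppose that $x\mapsto G(rx)\overline{G(r'x)}$ is well sampled for all positive rationals $r,r'$. Then for every admissible $f$ we have
$$
\sum_{m\in\N}(f(m)-\mu_f)\,G(m)=o(X).
$$
\end{proposition}

For $g\colon\N\to\C$ and $\kappa\in C_c(\R)$ we put
$$
g^\kappa(y):=\sum_{n\in\N}g(n)\,\kappa(y-n),\qquad y\in\R.
$$

\begin{proposition}\label{P:twisted}
Let $\alpha\in\R\setminus\{0,1,2,\ldots\}$ and $\xi\in\R\setminus\{0\}$. For $j=1,\ldots,\ell$ let $\beta_j,t_j\in\R\setminus\{0\}$, $c_j>0$, and $\kappa_j\in C_c(\R)$. Let $\rho\in C_c(\R\setminus\{0,t_1,\ldots,t_\ell\})$. Suppose that
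\begin{enumerate}[(a)]
\item $\ell\leq2$, or
\item $\alpha/\beta_j\in\Q\setminus\Z$ for $j=1,\ldots,\ell$.
\end{enumerate}
Then, uniformly over multiplicative functions $g_1,\ldots,g_\ell\colon\N\to\U$, we have
\begin{equation}\label{E:twisted}
\int_\R\rho(t)\,e(\xi X|t|^\alpha)\prod_{j=1}^\ell g_j^{\kappa_j}\big(c_jX|t-t_j|^{\beta_j}\big)\,dt=o(1).
\end{equation}
\end{proposition}

Note that the points $t_j$ are allowed to coincide.

\begin{proof}[Proof of Theorems~\ref{T:main} and \ref{T:higher} assuming Propositions~\ref{P:criterion} and \ref{P:twisted}]
Consider a function of the form
\begin{equation}\label{E:G}
G(x):=\rho(x/X)\prod_{j=1}^\ell g_j^{\kappa_j}\big(X\phi_j(x/X)\big),
\end{equation}
where $\rho\in C_c^\infty((0,\infty))$, $\kappa_j\in C_c^\infty(\R)$, and $\phi_j(s)=(A_j+B_js^a)^{1/b_j}$ is diagonal on the support of $\rho$, with $1/a\notin\N$. Such a function is regular.

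We claim that $G$ is well sampled if $\ell\leq2$, or if $b_j/a\in\Q\setminus\Z$ for all $j$. Let $\widehat G(k):=\int G(x)e(-kx)\,dx$. By regularity $\widehat G(k)\ll X/k^2$ for $k\neq0$. So by Poisson summation it suffices to show that $\widehat G(k)=o(X)$ for each fixed non-zero integer $k$. Under the substitution $t=(x/X)^a$ we have
$$
x=Xt^{1/a},\qquad \phi_j(x/X)=|B_j|^{1/b_j}\,|t+A_j/B_j|^{1/b_j}.
$$
Hence $\widehat G(k)/X$ is an integral as in \eqref{E:twisted}, with $\alpha=1/a$, $\xi=-k$, $\beta_j=1/b_j$, and $t_j=-A_j/B_j$. The claim follows from Proposition~\ref{P:twisted}.

For $r>0$ the function $s\mapsto\phi_j(rs)$ is diagonal with the same exponents as $\phi_j$. So $G(rx)\overline{G(r'x)}$ is again of the form \eqref{E:G}, with $2\ell$ factors. Proposition~\ref{P:criterion} now gives, for admissible $f$,
\begin{equation}\label{E:smooth}
\sum_m(f(m)-\mu_f)G(m)=o(X)\quad\text{if $\ell=1$, or if $b_j/a\in\Q\setminus\Z$ for all $j$.}
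\end{equation}

Next let $\ell=1$, let $\rho$ be supported in $I$, and let $g$ be real valued. Since $\phi'$ does not vanish on $I$, the substitution $y=X\phi(x/X)$ gives
$$
\int G(x)\,dx=\int\rho_1(y/X)g^\kappa(y)\,dy=\Big(\int\kappa\Big)\sum_ng(n)\rho_1(n/X)+O(1),
$$
where $\rho_1\in C_c^\infty((0,\infty))$ and $\int\rho_1=\int\rho$. Using the claim, partial summation, and \eqref{E:lip}, we get
\begin{equation}\label{E:onepoint}
\frac1X\sum_m\rho(m/X)\,g^\kappa\big(X\phi(m/X)\big)=\Big(\int\rho\Big)\Big(\int\kappa\Big)\,\E_{n\leq X}\,g(n)+o(1).
\end{equation}

It remains to remove the smoothing. Given $\delta>0$ and bounded intervals $J_j$, choose smooth compactly supported functions with $0\leq\rho\leq\one_I$ and $0\leq\kappa_j\leq\one_{J_j}\leq\kappa_j^+$, such that $\int(\one_I-\rho)\leq\delta$ and $\int(\kappa_j^+-\kappa_j)\leq\delta$. Apply \eqref{E:onepoint} with $g=1$ and $\kappa=\kappa_j^+-\kappa_j$. It shows that replacing each $\kappa_j$ by $\one_{J_j}$ changes the sequence $(G(m))$ by $O(\delta X)+o(X)$ in $\ell^1$ norm. Replacing then $\rho$ by $\one_I$ has the same effect. So \eqref{E:smooth} and \eqref{E:onepoint} also hold for $\rho=\one_I$ and $\kappa_j=\one_{J_j}$.

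For $\ell=1$ these two estimates give Theorem~\ref{T:main}, the count of $\Lambda_X$ being the case $g=1$ of \eqref{E:onepoint}. Taking $J_j=[-h_j,1-h_j)$ in \eqref{E:smooth} gives Theorem~\ref{T:higher}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C:signs} and \ref{C:smooth}]
Let $\phi(s):=(1-s^k)^{1/k}$. For Corollary~\ref{C:signs} we apply Theorem~\ref{T:main}(i) with $J=[0,1)$ and $I=[\delta,1-\delta]$, and then let $\delta\to0$. Taking $f,g\in\{1,\lambda\}$ gives (i). Taking for $f,g$ the indicators of the $X^{1/u}$-smooth and $X^{1/v}$-smooth numbers gives (ii). By (ii), the pair $(\log P^+(m),\log P^+(n))/\log X$ converges in law to a pair of independent variables with the same continuous distribution, and (iii) follows.

For Corollary~\ref{C:smooth} take $X=N^{1/k}$, $I=[1/3,2/3]$, $J=[-\ve/k,0]$, and let $f=g$ be the indicator of the $N^\ve$-smooth numbers. By the mean value theorem, for large $N$ every $(m,n)\in\Lambda_X$ satisfies $0\leq m^k+n^k-N\leq\ve X^{k-1}$.
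\end{proof}

\section{Proof of the orthogonality criterion}\label{S:criterion}

\subsection{Short sums with a prime factor of given size}
Integers with a prime factor of size about $T$ have density $O(1/\log T)$. The saving in Theorem~\ref{T:MR} is strong enough to control short sums over this sparse set.

\begin{lemma}\label{L:short}
Let $f$ be admissible, let $c\in\{1,f\}$, and fix $L\in\N$ and $C\geq1$. For large $T$, let $\CP$ be the set of primes in $(T,(1+1/L)T]$, let $\sigma:=\sum_{p\in\CP}1/p$, and let $h:=[T^{3/4}]$. Then
$$
\lim_{T\to\infty}\limsup_{X\to\infty}\frac1{h\sigma TX}\int_{TX/C}^{CTX}\Big|\sum_{p\in\CP}\ \sum_{m\colon y\leq pm\leq y+h}c(p)(f(m)-\mu_f)\Big|\,dy=0.
$$
\end{lemma}

\begin{proof}
It suffices to integrate over $[Y,2Y]$, where $Y=2^iTX$ and $i\in\Z$ is fixed. For a sequence $u$ and a function $\Phi$, which may depend on $X$, we write
$$
u_h(y):=\frac1h\sum_{y\leq n\leq y+h}u(n),\qquad\norm{\Phi}_*:=\limsup_{X\to\infty}\frac1Y\int_Y^{2Y}|\Phi(y)|\,dy.
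$$
If $u$ is bounded uniformly in $X$, then $\norm{u_h}_*\leq\limsup_{X}\E_{Y\leq n\leq2Y}|u(n)|$. In this proof $o(\sigma)$ refers to $T\to\infty$. By the prime number theorem $\sigma\asymp_L1/\log T$. Put
$$
F(n):=\sum_{p\in\CP,\ pm=n}c(p)f(m),\qquad F^0(n):=\sum_{p\in\CP,\ p\mid n}c(p),\qquad\sigma_c:=\sum_{p\in\CP}\frac{c(p)}p.
$$
We have to show that $\norm{F_h-\mu_fF^0_h}_*=o(\sigma)$.

For $y\notin\Z$, whether $[y,y+h]$ contains a multiple of $p$ depends only on $[y]$ modulo $p$. These events are independent and have probabilities $h/p$. A variance computation gives $\norm{F_h^0-\sigma_c}_*\leq\sqrt{\sigma/h}=o(\sigma)$. So it suffices to prove that
\begin{equation}\label{E:shortgoal}
\norm{F_h-\mu_f\sigma_c}_*=o(\sigma).
\end{equation}

Let $f_0,f_1$ be the multiplicative functions that agree with $f$ at powers of primes outside $\CP$, and satisfy $f_0(p^k)=0$ and $f_1(p^k)=c(p)$ for $p\in\CP$, $k\in\N$. They are real valued in case (R) and strongly aperiodic in case (A). We have
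$$
|F(n)-f_1(n)+f_0(n)|\leq2\,|\{(p,p')\in\CP^2\colon pp'\mid n\}|,
$$
and the right hand side has mean $2\sigma^2$. Define $\CS_Y$ using $P_1:=(\log T)^{500}$ and $Q_1:=\sqrt T$. Theorem~\ref{T:MR}, applied to $f_0$ and $f_1$, gives
$$
\norm{(F\one_{\CS_Y})_h-\nu}_*\ll\sigma^2+(\log T)^{-20}=o(\sigma).
$$
Here $\nu$ does not depend on $y$, and $\nu=0$ in case (A). If $pm\notin\CS_Y$, then $m\notin\CS_Y$. So \eqref{E:sieve} gives
$$
\norm{(F-F\one_{\CS_Y})_h}_*\ll\sigma\,\frac{\log P_1}{\log Q_1}=o(\sigma).
$$
Hence $\norm{F_h-\nu}_*=o(\sigma)$, which is \eqref{E:shortgoal} in case (A). In case (R), by \eqref{E:lip}, the mean of $F_h-\mu_f\sigma_c$ on $[Y,2Y]$ tends to $0$ as $X\to\infty$. So $\norm{\nu-\mu_f\sigma_c}_*=o(\sigma)$, and \eqref{E:shortgoal} follows again.
\end{proof}

\subsection{Proof of Proposition~\ref{P:criterion}}
Let $C$ be the regularity constant of $G$; implied constants may depend on it. Fix $L\in\N$ and let $T_i:=(1+1/L)^i$. Let $\CP_i$ be the set of primes in $(T_i,T_{i+1}]$ and let $\sigma_i:=\sum_{p\in\CP_i}1/p$. The index $i$ ranges over $[i_0,i_1]$, where $i_0$ is large and $i_1$ is so large that $\Sigma:=\sum_i\sigma_i\geq1$.

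For each of the two choices $c=1$ and $c=f$ we define an operator on $L^2(\R)$ by
$$
R_{i,c}H(x):=\E_{p\in\CP_i}\,c(p)\,H(px/T_i).
$$
It is a contraction, and it commutes with its adjoint
$$
R_{i,c}^*H(x)=\E_{p\in\CP_i}\,\overline{c(p)}\,(T_i/p)\,H(T_ix/p).
$$
Let
$$
R:=\frac1{2\Sigma}\sum_{i,c}\sigma_iR_{i,c}R_{i,c}^*,\qquad G_1:=(1-R)^LG,\qquad G_2:=\sum_{j=0}^{L-1}(1-R)^jG.
$$
Then $G=G_1+RG_2$. Since $0\leq R\leq1$, and $x(1-x)^{2L}\leq1/L$ on $[0,1]$, we have
\begin{equation}\label{E:energy}
\frac1{2\Sigma}\sum_{i,c}\sigma_i\norm{R_{i,c}G_1}_2^2=\langle RG_1,G_1\rangle\leq\frac{\norm{G}_2^2}L\ll\frac XL.
\end{equation}
The operator $R$ is a combination of dilations by ratios $p/p'$ of primes in the same set $\CP_i$, and $(1+1/L)^L<3$. So $G_1$ and $G_2$ are linear combinations of functions $G(rx)$, where $r$ runs over a finite set of rationals in $[1/3,3]$ that is independent of $X$. The absolute values of the coefficients have sum at most $2^L$. In particular, $G_1$ and $G_2$ are supported in $[X/(3C),3CX]$.

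\smallskip
\emph{The contribution of $G_1$.} The number of prime factors of $n$ in $\bigcup_i\CP_i$ has mean $\Sigma$ and variance at most $\Sigma$. Also $c(pm)=c(p)c(m)$ unless $p\mid m$. So for $c\in\{1,f\}$ and large $X$, the Cauchy--Schwarz inequality gives
$$
\sum_nc(n)G_1(n)=\frac1\Sigma\sum_i|\CP_i|\sum_{m\leq3CX/T_i}c(m)\,(R_{i,c}G_1)(T_im)+O\Big(\frac{2^LX}{\sqrt\Sigma}\Big).
$$
The function $x\mapsto(R_{i,c}G_1)(T_ix)$ is a combination, with bounded coefficients, of a fixed finite set of rational dilates of $G$. Our hypothesis therefore gives
$$
\sum_m|(R_{i,c}G_1)(T_im)|^2=T_i^{-1}\norm{R_{i,c}G_1}_2^2+o(X).
$$
We apply the Cauchy--Schwarz inequality in $m$ and then in $i$, and use $|\CP_i|/T_i\leq2\sigma_i$ and \eqref{E:energy}. This yields $\sum_nc(n)G_1(n)\ll X(L^{-1/2}+2^L\Sigma^{-1/2})+o(X)$ for both choices of $c$. Hence
\begin{equation}\label{E:G1}
\limsup_{X\to\infty}\frac1X\Big|\sum_m(f(m)-\mu_f)G_1(m)\Big|\ll L^{-1/2}+2^L\Sigma^{-1/2}.
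\end{equation}

\smallskip
\emph{The contribution of $RG_2$.} The function $RG_2$ is a convex combination of the functions $R_{i,c}H$ with $H:=R_{i,c}^*G_2$. Each $H$ is supported in $[X/(3C),6CX]$ and satisfies $|H|,|H'|\ll2^L$. Let $h:=[T_i^{3/4}]$. Then
$$
H(n/T_i)=\frac1h\int_{n-h}^nH(y/T_i)\,dy+O(2^LT_i^{-1/4}),
$$
and both main terms vanish unless $n\ll T_iX$. So $\sum_m(f(m)-\mu_f)(R_{i,c}H)(m)$ equals
$$
\frac1{h|\CP_i|}\int H(y/T_i)\sum_{p\in\CP_i}\ \sum_{m\colon y\leq pm\leq y+h}c(p)(f(m)-\mu_f)\,dy+O(2^LXT_i^{-1/4}).
$$
Since $|\CP_i|\geq\sigma_iT_i$, Lemma~\ref{L:short} shows that
\begin{equation}\label{E:G2}
\limsup_{X\to\infty}\frac1X\Big|\sum_m(f(m)-\mu_f)(RG_2)(m)\Big|\leq\delta_L(i_0),
\end{equation}
where $\delta_L(i_0)$ does not depend on $i_1$ and tends to $0$ as $i_0\to\infty$.

We add \eqref{E:G1} and \eqref{E:G2}, and let $i_1$, then $i_0$, and then $L$ tend to infinity. This proves Proposition~\ref{P:criterion}.\qed

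\section{Proof of the estimate for twisted correlations}\label{S:twisted}

\subsection{Sums of random matchings}
The point of the next lemma is that the logarithm involves the size $s$ of a single summand and not the dimension $V$, over which we will have no useful control.

\begin{lemma}\label{L:matchings}
Let $N,V,s,m,L\in\N$ with $V\leq Lms$. Let $M_1,\ldots,M_N$ be independent random complex $V\times V$ matrices with mean zero. Suppose that in each $M_i$ the absolute values of the entries have sum at most $1$ in every row and column, and sum at most $s$ in total. Then
$$
\bE\max_{\gamma,\gamma'\in\U^V}\Big|\sum_{i=1}^N\langle M_i\gamma,\gamma'\rangle\Big|\ll Ns\Big(\frac1L+L\sqrt{\frac{m\log(2Ls)}N}\Big).
$$
\end{lemma}

\begin{proof}
After adding zero rows and columns we can assume that $V=Lms$. By convexity we can restrict to vectors $\gamma,\gamma'$ with entries of modulus one. By rotating $\gamma$ we can replace the absolute value by the real part. Put
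$$
H_i:=\begin{pmatrix}0&M_i^*\\ M_i&0\end{pmatrix},\qquad x:=\frac{(\gamma,\gamma')}{\sqrt{2V}}\in\C^{2V},\qquad h_i:=\langle H_ix,x\rangle=\frac{\operatorname{Re}\langle M_i\gamma,\gamma'\rangle}V.
$$
Then $x$ is a unit vector and $\norm{H_i}\leq1$ by Schur's test. Our assumptions also give $|h_i|\leq s/V$ and $\norm{H_ix}^2\leq s/V$.

The operator $U_i:=\sqrt{1-H_i^2}+\sqrt{-1}\,H_i$ is unitary. Since $0\leq1-\sqrt{1-H_i^2}\leq H_i^2$, we can write $\langle U_ix,x\rangle=1+\omega_i$, where $\operatorname{Im}\omega_i=h_i$ and $|\omega_i|\leq2s/V=2/(Lm)$.

Let $A_i$ be the imaginary part of the restriction of $U_i^{\otimes m}$ to the symmetric power $\operatorname{Sym}^m(\C^{2V})$. It is a Hermitian operator of norm at most $1$, and
$$
\langle A_ix^{\otimes m},x^{\otimes m}\rangle=\operatorname{Im}\,(1+\omega_i)^m=mh_i+O(L^{-2}).
$$
For every fixed $x$ of the above form we have $\bE h_i=0$. Hence
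$$
\langle(\bE A_i)x^{\otimes m},x^{\otimes m}\rangle=O(L^{-2}).
$$
So for all $\gamma,\gamma'$ simultaneously,
$$
\operatorname{Re}\sum_{i=1}^N\langle M_i\gamma,\gamma'\rangle=Ls\sum_{i=1}^Nmh_i\leq Ls\Big\Vert\sum_{i=1}^N(A_i-\bE A_i)\Big\Vert+O\Big(\frac{Ns}L\Big).
$$
The symmetric power has dimension $\binom{2V+m-1}m\leq(3eLs)^m$. The lemma now follows from \eqref{E:hoeffding}.
\end{proof}

\subsection{Choice of dilations and translations}

\begin{lemma}\label{L:labels}
Let $\ve\in(0,1)$ and $P\in\N$. There exist $D,Q\in\N$, a non-empty set $\cD\subset[D,2D)$ of squarefree integers with all prime factors larger than $P$, and $Q$-periodic sets $W_d\subset d\Z$, $d\in\cD$, such that:
\begin{enumerate}[(i)]
\item for every $d\in\cD$, the set $\{n\in\Z\colon dn\notin W_d\}$ has density at most $\ve$;
\item every interval of length $D$ contains at most $|\cD|/\Delta$ elements of $\bigcup_{d\in\cD}W_d$, where $\Delta:=\ve^{-1}\log(2|\cD|)$.
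\end{enumerate}
In particular, $|\cD|\geq\Delta$.
\end{lemma}

\begin{proof}
Let $r$ be a large integer and $k:=r^3$. For integers $i\in[\sqrt r,r]$ we call the set of primes in $(2^{i-1},2^i]$ a block. Each block has at least $2k$ elements, all larger than $P$. Let $Q$ be the product of the primes in all the blocks. Let $\cD^*$ be the set of divisors of $Q$ with exactly $k$ prime factors in each block. Choose a power of two $D$ for which $\cD:=\cD^*\cap[D,2D)$ is as large as possible. Let $W_d$ be the set of multiples of $d$ that are divisible by at least two of the prime factors of $Q/d$.

At least half of the primes in each block divide $Q/d$, so $\sum_{p\mid Q/d}1/p\gg\log r$. By Chebyshev's inequality the density in (i) is $O(1/\log r)$.

Let $w\in W_d$, and let $p\neq p'$ divide both $w$ and $Q/d$. Remove two prime factors from $d$, one from the block of $p$ and one from the block of $p'$, and insert $p$ and $p'$ in their place. This produces at least $\binom k2$ different divisors of $w$ in $\cD^*\cap[D/4,8D)$. By the choice of $D$ this set has at most $5|\cD|$ elements, and each of them has at most $5$ multiples in an interval of length $D$. So the number of elements in (ii) is at most $25|\cD|/\binom k2\ll|\cD|/r^6$. Finally $|\cD|\leq D\leq2^{kr^2}$, so $\log(2|\cD|)\ll r^5$. Both properties follow if $r$ is large enough. The last assertion holds because the sets $W_d$ are non-empty.
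\end{proof}

\begin{lemma}\label{L:translations}
Let $C\in\N$ and let $E\subset[-C,C]$ be finite. There is a finite non-empty set $\CB\subset[0,1)$ with $|\CB+E|\leq(4C+2)|\CB|$.
\end{lemma}

\begin{proof}
A large box $F$ in the free Abelian group generated by $E$ satisfies $|F+E|\leq2|F|$. Let $F_k:=F\cap[k,k+1)$ for $k\in\Z$. Every real number lies in at most $2C+1$ of the sets $F_k+E$. Hence $\sum_k|F_k+E|\leq(4C+2)\sum_k|F_k|$, and we can take $\CB:=F_k-k$ for a suitable $k$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:twisted}}
In case (a) we can assume that $\ell=2$, by inserting a factor with $g_2=1$ and $\kappa_2(y)=\max(1-|y|,0)$. Implied constants may depend on the fixed data in the proposition. They do not depend on $X$, on the functions $g_j$, or on the parameter $\ve$ introduced below. A change of variables shows that for every $u\colon\N\to\C$ we have
\begin{equation}\label{E:L1}
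\int|\rho(t)|\,\big|u^{\kappa_j}(c_jX|t-t_j|^{\beta_j})\big|\,dt\ll\frac1X\sum_{n\leq CX}|u(n)|,
\end{equation}
where $C$ depends only on the fixed data.

\smallskip
\emph{Step 1: reduction to completely multiplicative functions of modulus one.}
Write $g_j=g*u$, where $g$ is completely multiplicative and agrees with $g_j$ at the primes. Then $u$ is multiplicative, $u(p)=0$, and $|u(p^k)|\leq2$. So $\sum_q|u(q)|/q$ converges uniformly in $g_j$. We have
$$
g_j^{\kappa_j}(y)=\sum_{q\in\N}u(q)\,g^{\kappa_j(q\,\cdot)}(y/q).
$$
By \eqref{E:L1}, the terms with $q>q_0$ contribute $O(\sum_{q>q_0}|u(q)|/q)$ to \eqref{E:twisted}. Each remaining term gives an integral of the same form, with other $c_j$ and $\kappa_j$. Treating one $j$ at a time, we can assume that all $g_j$ are completely multiplicative.

For every $z\in\U$ there is a random variable $\zeta$ of modulus one with $\bE\zeta^k=z^k$ for all $k\geq0$; if $|z|<1$ its law is given by the Poisson kernel. Choose such variables independently for all the values $g_j(p)$. This expresses the integral as an average of integrals in which all $g_j$ are completely multiplicative and of modulus one. We assume this from now on.

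\smallskip
\emph{Step 2: averaging over affine substitutions.}
Fix a small $\ve>0$. For each $j$, Lemma~\ref{L:labels} provides $D_j$, $\cD_j$, $\Delta_j$, and sets $W_{j,d}$. Let $Q$ be a common period of all these sets. In case (a) we make the same choice for $j=1$ and $j=2$. In case (b) we choose them successively, so that different $j$ involve disjoint sets of primes. Let $\cD:=\cD_1\times\cdots\times\cD_\ell$ and $s:=|\cD|$. For $\bd=(d_1,\ldots,d_\ell)\in\cD$ put
$$
y_\bd:=\prod_{j=1}^\ell(d_j/D_j)^{1/\beta_j}\asymp1.
$$
Let $E:=\{y_\bd t_j\colon\bd\in\cD,\ 1\leq j\leq\ell\}$, let $\CB$ be given by Lemma~\ref{L:translations}, and let $N:=|\CB|$. Then
\begin{equation}\label{E:N}
\Delta_1\leq|\cD_1|\leq|E|\leq|\CB+E|\ll N.
\end{equation}
None of these objects depends on $X$.

Fix $(z,\bd)\in\CB\times\cD$. In \eqref{E:twisted} we replace $g_j(n)$ by $g_j(n)\one_{W_{j,d_j}}(d_jn)$ for each $j$. By \eqref{E:L1} and Lemma~\ref{L:labels}(i) the error is $O(\ve)+o(1)$. We then substitute $t=(\tau-z)/y_\bd$. We have
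$$
d_j\cdot c_jX|t-t_j|^{\beta_j}=c_jX\,d_jy_\bd^{-\beta_j}\,|\tau-z-y_\bd t_j|^{\beta_j}.
$$
The number $d_jy_\bd^{-\beta_j}$ does not depend on $d_j$. So the right hand side depends on $(z,\bd)$ only through
$$
v_j=v_j(z,\bd):=\big(z+y_\bd t_j,\ (d_i)_{i\neq j}\big),
$$
and we denote it by $u_{j,v_j}(\tau)$. Put also
$$
\rho_{z,\bd}(\tau):=y_\bd^{-1}\rho\Big(\frac{\tau-z}{y_\bd}\Big),\qquad\theta_{z,\bd}(\tau):=\xi X|\tau-z|^\alpha y_\bd^{-\alpha},\qquad\zeta_\bd:=\prod_{j=1}^\ell\overline{g_j(d_j)}.
$$
The functions $\rho_{z,\bd}$ are $O(1)$ and are supported in a common compact interval $I_0$ of length $O(1)$. Since $g_j(n)=\overline{g_j(d_j)}\,g_j(d_jn)$, the integrand becomes
\begin{equation}\label{E:edge}
S_{z,\bd}(\tau):=\zeta_\bd\,\rho_{z,\bd}(\tau)\,e(\theta_{z,\bd}(\tau))\prod_{j=1}^\ell\ \sum_{w\in W_{j,d_j}}g_j(w)\,\kappa_j\Big(\frac{u_{j,v_j}(\tau)-w}{d_j}\Big).
\end{equation}
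Averaging over $(z,\bd)$, we see that the integral in \eqref{E:twisted} equals
\begin{equation}\label{E:averaged}
\frac1{Ns}\int_{I_0}\sum_{(z,\bd)\in\CB\times\cD}S_{z,\bd}(\tau)\,d\tau+O(\ve)+o(1).
\end{equation}

\smallskip
\emph{Step 3: separating the singularities.}
For $Z\subset\CB\cup(\CB+E)$ let
$$
\Omega_Z:=\{(z,\bd)\in\CB\times\cD\colon z\in Z\text{ and }z+y_\bd t_j\notin Z\text{ for all }j\}.
$$
Recall that all $t_j$ are non-zero. So if $Z$ is a uniformly random subset, then every $(z,\bd)$ belongs to $\Omega_Z$ with the same probability $2^{-1-k}$, where $k:=|\{t_1,\ldots,t_\ell\}|$. In view of \eqref{E:averaged}, it suffices to prove for each fixed $Z$ that
\begin{equation}\label{E:goal}
\limsup_{X\to\infty}\int_{I_0}\Big|\sum_{(z,\bd)\in\Omega_Z}S_{z,\bd}(\tau)\Big|\,d\tau\ll\ve^{1/5}Ns.
\end{equation}
We pass to a sequence of values of $X$ along which the upper limit is attained and the numbers $\zeta_\bd$ converge. We replace these numbers by their limits.

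Let $K$ be the closure of the subgroup $\{(xy_\bd^{-\alpha})_{\bd\in\cD}\colon x\in\R\}$ of $\T^{\cD}$. Note that $(\theta_{z,\bd}(\tau))_{\bd\in\cD}$ lies in $K$ for every $z$. Consider free variables $\theta=(\theta_{z,\bd})\in K^{\CB\cap Z}$ and real $u=(u_{j,v})$, where $v$ ranges over $v_j(\Omega_Z)$. Define
$$
\Psi(\tau,u,\theta):=\sup_{\gamma}\Big|\sum_{(z,\bd)\in\Omega_Z}\zeta_\bd\,\rho_{z,\bd}(\tau)\,e(\theta_{z,\bd})\prod_{j=1}^\ell\ \sum_{w\in W_{j,d_j}}\gamma_j(v_j,w)\,\kappa_j\Big(\frac{u_{j,v_j}-w}{d_j}\Big)\Big|,
$$
where the supremum is over all choices of numbers $\gamma_j(v,w)\in\U$. As a supremum of a bounded equicontinuous family, $\Psi$ is continuous. It is $Q$-periodic in each variable $u_{j,v}$, because a shift by $Q$ can be absorbed in $\gamma_j(v,\cdot)$. By \eqref{E:edge}, the integrand in \eqref{E:goal} is at most $\Psi(\tau,u(\tau),\theta(\tau))$.

\smallskip
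\emph{Step 4: the phases become independent.}
Consider the image of Lebesgue measure on $I_0$ under the map $\tau\mapsto(\tau,u(\tau)\bmod Q,\theta(\tau))$. After passing to a subsequence, these measures converge weakly. We claim that the limit is the product of a measure in the variables $(\tau,u)$ and the Haar measure of $K^{\CB\cap Z}$.

To see this, we integrate the product of a continuous function $\chi(\tau)$, a character in $u$, and a non-trivial character in $\theta$. The result is $\int_{I_0}\chi(\tau)e(X\psi(\tau))\,d\tau$, where
$$
\psi(\tau)=\sum_{z\in\CB\cap Z}a_z|\tau-z|^\alpha+\psi_1(\tau).
$$
Here $\psi$ does not depend on $X$, the real numbers $a_z$ are not all zero, and $\psi_1$ is a real linear combination of functions $|\tau-x|^{\beta_j}$ with $x\notin Z$.

Take an open interval that avoids the finitely many points $z$ and $x$. On it, each function $|\tau-x|^\beta$ that occurs in $\psi$ is a non-zero constant multiple of a branch of $(\tau-x)^\beta$, and this branch continues analytically to the upper half-plane. Choose $z$ with $a_z\neq0$. Since $\alpha$ is not a non-negative integer, some derivative of $(\tau-z)^\alpha$ is unbounded as $\tau\to z$. The derivatives of all the other terms stay bounded. So $\psi$ is real analytic and non-constant on the interval, and it maps Lebesgue measure to an absolutely continuous measure. By the Riemann--Lebesgue lemma the integral tends to $0$, which proves the claim.

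Thus \eqref{E:goal} will follow if we show that for every fixed $\tau$ and $u$ we have
\begin{equation}\label{E:random}
\bE\,\Psi(\tau,u,\theta)\ll\ve^{1/5}Ns,
\end{equation}
where the vectors $(\theta_{z,\bd})_{\bd\in\cD}$, $z\in\CB\cap Z$, are independent and Haar distributed in $K$. Each coordinate $\theta_{z,\bd}$ is then uniform on $\T$.

\smallskip
\emph{Step 5: proof of \eqref{E:random}.}
The map $v_j$ takes at most $|\CB+E|\,s/|\cD_j|$ values. The variable $\gamma_j(v,w)$ matters only if $w\in\bigcup_dW_{j,d}$ and $|w-u_{j,v}|\ll D_j$. By Lemma~\ref{L:labels}(ii) and \eqref{E:N}, the number $V_j$ of such pairs $(v,w)$ satisfies
\begin{equation}\label{E:V}
V_j\ll Ns/\Delta_j\ll\ve Ns.
\end{equation}

Suppose first that we are in case (b). The numbers $y_\bd^{-\alpha}$ are proportional to $\prod_jd_j^{-\alpha/\beta_j}$. The exponents are non-integer rationals, the $d_j$ are squarefree, and different $j$ involve different primes. So these numbers are linearly independent over $\Q$ by Section~\ref{SS:radicals}. Hence $K=\T^\cD$, and all the $\theta_{z,\bd}$ are independent. By multilinearity, at the cost of a factor $2^\ell$ we can restrict the supremum in $\Psi$ to $\gamma_j(v,w)\in\{-1,1\}$. By \eqref{E:V} this leaves $2^{O(\ve Ns)}$ choices. For each choice we have a sum of at most $Ns$ independent variables of mean zero and size $O(1)$. Hoeffding's inequality and the union bound give $\bE\Psi\ll\ve^{1/2}Ns$.

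Suppose now that we are in case (a). Then $\Delta_1=\Delta_2=:\Delta$ and $s=|\cD_1|^2$, so $\log(2s)\leq2\ve\Delta$. The sum in $\Psi$ is a bilinear form in $\gamma_1$ and $\gamma_2$. Let $M_z$ be the matrix of the terms with a given $z$, with $M_z:=0$ for $z\in\CB\setminus Z$. We add zero rows or columns to make these matrices square. They are independent and have mean zero.

Each $\bd$ contributes $O(1)$ entries of size $O(1)$ to $M_z$, because $W_{j,d_j}\subset d_j\Z$ and $\kappa_j$ has compact support. For fixed $z$ the maps $\bd\mapsto v_j(z,\bd)$ are injective, since $t_j\neq0$. So different $\bd$ contribute to different rows and to different columns. Therefore, after division by a constant, the matrices $M_z$ satisfy the conditions on the entries in Lemma~\ref{L:matchings}.

We take $m:=\lceil N/\Delta\rceil$ and $L:=\lceil\ve^{-1/4}\rceil$. By \eqref{E:V} we have $\max(V_1,V_2)\leq Lms$ if $\ve$ is small enough, and by \eqref{E:N} we have $m\ll N/\Delta$. Lemma~\ref{L:matchings} gives
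$$
\bE\Psi\ll Ns\Big(\frac1L+L\sqrt{\frac{\log(2Ls)}\Delta}\Big)\ll Ns\,\ve^{1/4}\sqrt{\log(1/\ve)}\ll\ve^{1/5}Ns.
$$
This proves \eqref{E:random} in both cases. Since $\ve$ can be taken arbitrarily small, Proposition~\ref{P:twisted} follows.\qed

\end{document}
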